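\documentclass[11pt, onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\begin{document}
\title{On the Ergodic Actions of the Infinite Orthogonal Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schoenberg determined the covariances that are invariant under all rotations of a Hilbert space. We solve the corresponding classification problem for probability laws. Every ergodic measure preserving action of the orthogonal group of a separable infinite-dimensional Hilbert space is the quotient of a Gaussian action by a compact group of linear symmetries. The Gaussian action and the compact group are unique, and every isomorphism between two quotients is induced by a linear map. In particular, every isotropic random field on the Hilbert sphere that is continuous in probability is a pointwise function of independent pure $p$-spin Gaussian fields and one global random variable. For an ergodic field, this function is unique up to orthogonal changes of variables. We also characterize the isotropic fields on Hilbert space and the continuous collision probabilities that locality sensitive hashing can realize on spheres of all dimensions.
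\end{abstract}

\section{Introduction}
\IEEEPARstart{I}{sotropy} is a standard assumption on random functions of many variables, e.g., energy landscapes and hash functions. It becomes restrictive when it is imposed in every dimension at once, that is, when the symmetry group is the orthogonal group $\OO$ of an infinite-dimensional Hilbert space. The following results are classical:
\begin{itemize}
\item A continuous isotropic covariance on the unit sphere has the form $\sum_{k\ge0}a_k\ip{x}{y}^k$, with $a_k\ge0$ and $\sum_k a_k<\infty$ \cite{Sch42}. On the whole space, it is a mixture of squared exponentials \cite{Sch38};
\item The continuous unitary representations of $\OO$ are built from tensor powers of the defining representation \cite{Kir,Ols};
\item A rotation invariant random sequence is a scale mixture of i.i.d.~Gaussian sequences \cite{Fre}. Invariant infinite random matrices have explicit spectral parametrizations \cite{Ald81,OV}.
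\end{itemize}

The first two results concern second moments, and the third concerns linear and bilinear random functions. The general problem is to classify \emph{all} random objects with this symmetry, or equivalently all ergodic measure preserving actions of $\OO$. It is the case of the orthogonal group in the characterization program of Aldous \cite{Ald85}.

The closest earlier result is due to Kallenberg \cite{Kal95}, \cite[Ch.~8]{Kal05}; see also \cite[Sec.~2.6]{Ald09}. He represented rotation invariant multilinear random functionals by multiple Wiener--It\^o integrals. This supplies a Gaussian model for such functionals. A classification must in addition say how much of the Gaussian model can be recovered from the object, and when two models describe isomorphic objects. We know of no earlier answer to these questions for general actions of $\OO$.

In this article, we show that the Gaussian model can be recovered exactly up to a compact group. The contributions are:
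\begin{itemize}
\item a direct proof that every ergodic action is a factor of one Gaussian action (Section \ref{sec:rep}). This preparatory step is close in content to Kallenberg's theorem combined with \cite{Kir,Ols};
\item the main result, a complete classification of the ergodic actions and of the isomorphisms between them (Section \ref{sec:class}); and
\item the resulting description of isotropic random fields and random partitions (Section \ref{sec:fields}).
\end{itemize}

Two earlier ideas are used. The splitting of a tensor into products and an asymptotically Gaussian remainder appears in \cite{DS,HMP}. The passage from Gaussian self-couplings to compact groups is modeled on the theory of Lema\'nczyk, Parreau and Thouvenot \cite{LPT}, who studied single Gaussian automorphisms whose ergodic self-joinings are all Gaussian. We prove that the analogous property holds automatically for $\OO$.

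\section{Definition of the Actions}
\label{sec:def}
Let $H$ be a real Hilbert space with orthonormal basis $e_1,e_2,\dots$, and identify $\R^n$ with the span of $e_1,\dots,e_n$. The orthogonal group $\OO$ of $H$ carries the strong operator topology. It contains the compact groups $O(n)$ and the subgroups $\OO_m$ that fix $\R^m$ pointwise. The rational matrices in $\bigcup_nO(n)$ form a countable dense subgroup $D$.

Actions of $\OO$ must be defined modulo null sets, since they cannot in general be realized pointwise \cite{GTW}.

\begin{definition}[action]
An action is a homomorphism from $\OO$ to the automorphism group of the measure algebra of a standard probability space, such that $u\mapsto uf$ is continuous in $L^2$ for every $f\in L^2$. It is \emph{ergodic} if only the constants are invariant. A \emph{factor} is an action isomorphic to the restriction to an invariant sub-$\sigma$-algebra.
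\end{definition}

We give two constructions.

\subsection{The Gaussian Action}
The group $\OO$ acts on $H^{\otimes k}$ by $u^{\otimes k}$, and hence on
\begin{align}
\UU=\bigoplus_{k\ge1}\bigoplus_{i\ge1}H^{\otimes k}.
\end{align}
Let $G$ be an isonormal process on $\UU$, i.e., a centered Gaussian family with $\E\,G(a)G(b)=\ip{a}{b}$. The rule $uG(a)=G(ua)$ defines the \emph{Gaussian action}.

For a contraction $T$ on $\UU$, let $\Phi(T)$ be the operator on $L^2(G)$ that acts as $T^{\otimes r}$ on the $r$-th Wiener chaos. We use the following standard properties \cite[Ch.~4]{Jan}:
\begin{enumerate}
\item $\Phi(T)$ is a contraction, $\Phi(ST)=\Phi(S)\Phi(T)$, $\Phi(T^*)=\Phi(T)^*$, and $\Phi$ is continuous for the weak operator topologies;
\item if $P$ is the orthogonal projection onto $\KK$, then $\Phi(P)$ is the conditional expectation given $G|_\KK$. If $T$ is isometric on $\KK$, then $\Phi(T)$ acts on functions of $G|_\KK$ by substituting $G(Ta)$ for $G(a)$;
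\item if $G_1,G_2$ are jointly Gaussian isonormal processes with $\E\,G_1(a)G_2(b)=\ip{a}{Tb}$, then $\E\,\varphi(G_1)\psi(G_2)=\ip{\varphi}{\Phi(T)\psi}$.
\end{enumerate}

A vector of $H^{\otimes N}$ fixed by $\OO_m$ lies in $(\R^m)^{\otimes N}$. Indeed, any coordinate with an index above $m$ is repeated infinitely often and so vanishes. Applying this to the chaos kernels gives
\begin{align}
f\in L^2(G)\text{ is fixed by }\OO_m\quad\Longrightarrow\quad f\text{ is a function of }\{G(a):a\text{ is fixed by }\OO_m\}.\label{eq:fixed}
\end{align}
The case $m=0$ shows that the Gaussian action is ergodic.

\subsection{Actions Derived from a Compact Group}
Let $\CC$ be the set of contractions on $\UU$ that commute with $\OO$. It is compact and metrizable in the weak operator topology.

\begin{definition}[gauge pair]
A gauge pair $(\KK,\Gamma)$ consists of a closed invariant subspace $\KK\subseteq\UU$ and a strongly compact group $\Gamma$ of orthogonal operators on $\KK$ that commute with $\OO$. Its \emph{quotient action} is the Gaussian action restricted to the $\sigma$-algebra $\sA(\KK,\Gamma)$ of events that depend only on $G|_\KK$ and are invariant under $\Gamma$.
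\end{definition}

We extend operators on $\KK$ by zero, so that $\Gamma\subseteq\CC$. Then $L^2(\sA(\KK,\Gamma))$ is the space of vectors fixed by all $\Phi(\gamma)$, $\gamma\in\Gamma$. Quotient actions are ergodic, because they are factors of an ergodic action.

For example, take $\KK=\R^d\otimes H$. Then $G|_\KK$ consists of $d$ independent Gaussian linear forms $g_1,\dots,g_d$ on $H$, and $\Gamma=O(d)$ gives the action generated by the Wishart form $\sum_ig_i(x)g_i(y)$. Every compact metrizable group occurs as $\Gamma$, since it has a faithful orthogonal representation on $\ell^2$.

\subsection{Scope of This Article}
We prove that every ergodic action is a quotient action (Proposition \ref{pro:compact}), and that the gauge pair is unique up to linear equivalence (Proposition \ref{pro:unique}). No assumption is made beyond the continuity in Definition 1. The results are specific to infinite dimension, and we give no rates for finite-dimensional approximations. For the different questions that arise on the ordinary sphere, see \cite{BMT}.

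\section{Gaussian Representation of an Ergodic Action}
\label{sec:rep}
We first approximate an ergodic action by functions of finitely many Gaussian linear forms. We then identify the possible limits of such functions.

\subsection{Approximation by Linear Forms}
Let $W_n$ be isonormal on $\R^n\otimes H$, with $\OO$ acting on the second factor. We write $W_nx=(W_n(e_a\otimes x))_{a\le n}\in\R^n$. An \emph{$m$-frame} is an isometry $v:\R^m\to H$, and $\iota_m$ is the inclusion. Thus $W_nv$ is a standard Gaussian $n\times m$ matrix.

For a matrix $B$ with independent columns, put $[B]=B(B^{\mathrm T}B)^{-1/2}$. For fixed $M\le n$, the matrix $\Theta_n=[W_n\iota_M]$ is a uniformly distributed $M$-frame in $\R^n$. By the law of large numbers and Gaussian moment bounds,
\begin{align}
\|n^{-1/2}W_n\iota_M-\Theta_n\|\to0\quad\text{in every }L^p,\ p<\infty.\label{eq:poincare}
\end{align}

Fix an ergodic action. Every neighborhood of the identity contains some $\OO_m$. Hence the $\OO_m$-orbit of a given $f\in L^2$ stays arbitrarily close to $f$ when $m$ is large. The vector of least norm in the closed convex hull of this orbit is fixed by $\OO_m$. We can therefore choose random variables $f_1,f_2,\dots$ that generate the $\sigma$-algebra, such that $|f_j|\le1$ and $f_j$ is fixed by some $\OO_{m_j}$.

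\begin{proposition}
\label{pro:approx}
Along a sequence of integers $n\to\infty$, there are functions $Y_j^n$ of $W_n\iota_{m_j}$, with $|Y_j^n|\le1$, such that $(uY^n_j)_{j\ge1,\,u\in D}$ converges in law to $(uf_j)_{j\ge1,\,u\in D}$.
\end{proposition}

\begin{IEEEproof}
For an $m_j$-frame $v$, let $X_j(v)=uf_j$, where $u\in\OO$ is any extension of $v$. Nearby frames have extensions that are close in norm, so $X_j$ is uniformly continuous in $L^2$. For $n\ge m_j$, choose a jointly measurable version $X_j(v,\omega)\in[-1,1]$ on the frames in $\R^n$. Take $W_n$ independent of $\omega$, and define
\begin{align}
Y_j^{n,\omega}=X_j([W_n\iota_{m_j}],\omega),\qquad\text{so that}\qquad uY_j^{n,\omega}=X_j([W_nu\iota_{m_j}],\omega).
\end{align}

Consider a monomial $f=\prod_su_sf_{j_s}$ with $u_s\in D$. Choose $M$ such that $u_s\in O(M)$ and $m_{j_s}\le M$ for all $s$. By (\ref{eq:poincare}), $[W_nu_s\iota_{m_{j_s}}]-\Theta_nu_s\iota_{m_{j_s}}\to0$ in probability. Uniform continuity then gives
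\begin{align}
\E_\omega\E_W\Big|\prod_su_sY^{n,\omega}_{j_s}-\prod_sX_{j_s}(\Theta_nu_s\iota_{m_{j_s}},\omega)\Big|\to0.
\end{align}
The expectation of the second product over $W_n$ is $\int_{O(n)}qf\,dq$, the projection of $f$ onto the vectors fixed by $O(n)$. These projections decrease to the projection onto the constants, since $\bigcup_nO(n)$ is dense and the action is ergodic.

Consequently $\E_W\prod_su_sY_{j_s}^{n,\omega}\to\E f$ in probability. There are countably many monomials, so along a subsequence all of these limits hold for one fixed $\omega$. For bounded variables, convergence of all mixed moments implies convergence in law.
\end{IEEEproof}

\subsection{Properties of Multiple Integrals}
For $A\in(\R^n)^{\otimes k}$ and $h\in H^{\otimes k}$, let $J(A,h)$ be the $k$-fold Wiener--It\^o integral, with respect to $W_n$, of the symmetrization of $A\otimes h\in(\R^n\otimes H)^{\otimes k}$. Then $uJ(A,h)=J(A,uh)$, and $J(\sigma A,\sigma h)=J(A,h)$ for every permutation $\sigma$ of the slots. Integrals of different orders are orthogonal, and for equal orders
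\begin{align}
\E\,J(A,h)J(B,h')=\sum_{\sigma\in S_k}\ip{A}{\sigma B}\ip{h}{\sigma h'}.\label{eq:cov}
\end{align}
Every $L^p$ norm of $J(A,h)$ is at most $C_{p,k}\|A\|\|h\|$. The product formula reads
\begin{align}
J(B,h)J(C,h')=J(B\otimes C,h\otimes h')+\sum_\mu J(B\circ_\mu C,\ h\circ_\mu h').\label{eq:product}
\end{align}
Here $\mu$ runs over the nonempty partial matchings between the slots of $B$ and those of $C$, and $\circ_\mu$ contracts the matched slots. Integrals of order zero are constants. These facts can be found in \cite{Jan,NP}.

A division of the slots into two nonempty sets turns $A$ into a matrix, called a \emph{flattening}. Let $\delta(A)$ be the largest operator norm of a flattening, with $\delta(A)=0$ for $k=1$.

\begin{lemma}
\label{lem:clt}
Let $A_1^n,\dots,A_r^n$ be bounded sequences of tensors of fixed positive orders, with $\delta(A_s^n)\to0$. Fix $h_1,\dots,h_r$. If the covariance matrix of $(J(A_s^n,h_s))_{s\le r}$ converges, then this vector converges in law to the centered Gaussian vector with the limiting covariance.
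\end{lemma}

\begin{IEEEproof}
The theorems of Nualart--Peccati and Peccati--Tudor \cite[Chs.~5, 6]{NP} give this conclusion for any vector of multiple integrals of fixed orders with convergent covariance, provided that each symmetric kernel $g$, of order $k$, satisfies $\|g\otimes_lg\|\to0$ for $0<l<k$. If $N$ is the flattening of $g$ along $l$ slots, then
\begin{align}
\|g\otimes_lg\|=\|N^*N\|_{\mathrm{HS}}\le\|N\|_{\mathrm{op}}\|g\|.
\end{align}
Our kernel is an average of tensors $\sigma A\otimes\sigma h$, whose flattenings are Kronecker products. Hence $\|N\|_{\mathrm{op}}\le\delta(A)\|h\|\to0$.
\end{IEEEproof}

\subsection{Passage to the Limit}
\begin{proposition}
\label{pro:factor}
Every ergodic action is a factor of the Gaussian action.
\end{proposition}

\begin{IEEEproof}
Fix a free ultrafilter on the sequence in Proposition \ref{pro:approx}. All limits in $n$ below are taken along it. Let $\mathcal T_k$ be the Hilbert space ultraproduct of the spaces $(\R^n)^{\otimes k}$. It consists of the bounded sequences $A=(A^n)$, modulo null sequences, with inner product $\lim\ip{A^n}{B^n}$.

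By tightness and Kolmogorov's extension theorem, there is a family $Z(A,h)$ whose finite-dimensional laws are the limits of those of $J(A^n,h)$. All moments converge, by the $L^p$ bounds. Thus $Z$ is a bounded bilinear map on each $\mathcal T_k\times H^{\otimes k}$, and it satisfies (\ref{eq:cov}) and (\ref{eq:product}). The substitution $Z(A,h)\mapsto Z(A,uh)$ preserves the joint law, so it extends to all functions of $Z$. We denote it by $u$.

Call $A\in\mathcal T_k$ \emph{primitive} if it is orthogonal to all $\sigma(B\otimes C)$ with $B\in\mathcal T_l$, $C\in\mathcal T_{k-l}$ and $0<l<k$. Choosing $B^n,C^n$ to be top singular vectors of a flattening shows that a primitive $A$ has $\lim\delta(A^n)=0$. Finitely many limits along the ultrafilter can be realized along an ordinary subsequence. Lemma \ref{lem:clt} therefore shows that the variables $Z(A,h)$ with $A$ primitive are jointly centered Gaussian. Let $\mathscr F$ be the $\sigma$-algebra that they generate.

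We show by induction on $k$ that every $Z(A,h)$ is $\mathscr F$-measurable. The elements $A\in\mathcal T_k$ for which this holds for all $h$ form a closed subspace, invariant under permutations of the slots. It contains the primitive elements. It also contains each $B\otimes C$: by (\ref{eq:product}), $Z(B\otimes C,h\otimes h')$ is a polynomial in variables of lower order, and the tensors $h\otimes h'$ span a dense subspace. So the subspace is all of $\mathcal T_k$.

For $k\ge1$, write the $k$-th chaos component of $Y_j^n$ as
\begin{align}
Y_{j,k}^n=\sum_{\alpha\in\{1,\dots,m_j\}^k}J(A^n_{j,\alpha},e_\alpha),\qquad\|A_{j,\alpha}^n\|\le1,
\end{align}
where $e_\alpha=e_{\alpha_1}\otimes\dots\otimes e_{\alpha_k}$. Define $f'_{j,k}=\sum_\alpha Z(A_{j,\alpha},e_\alpha)$ and $f'_{j,0}=\lim\E Y_j^n$. For fixed $j$, these variables are orthogonal and their squared norms sum to at most one. Let $f_j'=\sum_kf'_{j,k}$.

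We must check that no mass escapes to high orders. Let $u_\rho\in D$ rotate each plane $\mathrm{span}(e_i,e_{m_j+i})$, $i\le m_j$, through an angle with cosine $\rho\in(0,1)$. Such rotations exist with $\rho$ arbitrarily close to one. Mehler's formula gives $\E\{Y_j^n\cdot u_\rho Y_j^n\}=\sum_k\rho^k\|Y^n_{j,k}\|_2^2$. By Proposition \ref{pro:approx},
\begin{align}
\lim_n\sum_{k>L}\|Y_{j,k}^n\|_2^2\le\frac{\|f_j-u_\rho f_j\|_2^2}{2(1-\rho^L)}.
\end{align}
The right side tends to zero when first $L\to\infty$ and then $\rho\to1$. Since the truncated expansions converge jointly in law, so do the full ones. Hence $(uf_j')_{j,\,u\in D}$ has the same law as $(uf_j)_{j,\,u\in D}$.

The variables $f_j'$ are functions of $Z(P_i,\cdot)$ for countably many primitive elements $P_i$, of orders $k_i$. Let $\mathcal V$ be the closed span of all $Z(P_i,h)$. It is an invariant Gaussian space. For sufficiently small $c_i>0$, the map $(h_i)\mapsto\sum_ic_iZ(P_i,h_i)$ from $\bigoplus_iH^{\otimes k_i}$ to $\mathcal V$ is bounded, commutes with $\OO$, and has dense range. Its polar decomposition identifies $\mathcal V$ with an invariant subspace of $\UU$. We may thus regard the $f_j'$ as variables of the Gaussian action.

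Finally, $uf_j\mapsto uf_j'$ defines an embedding of measure algebras. It commutes with $D$, and by continuity with $\OO$.
\end{IEEEproof}

\section{Classification of the Ergodic Actions}
\label{sec:class}
It remains to determine all factors of the Gaussian action. We study a factor through two copies of $G$ that are conditionally independent given that factor.

\subsection{Invariant Couplings}
The next lemma says that every invariant coupling of two copies of $G$ is a mixture of Gaussian couplings.

\begin{lemma}
\label{lem:coupling}
Let $G_1,G_2$ be isonormal processes on $\UU$ whose joint law is invariant under the simultaneous action of $\OO$. Then there is a random element $T$ of $\CC$ such that
\begin{align}
\E\,\varphi(G_1)\psi(G_2)=\E\,\ip{\varphi}{\Phi(T)\psi},\qquad\varphi,\psi\in L^2(G).
\end{align}
\end{lemma}
The proof applies Lemma \ref{lem:clt} to finite sections of $G_1$ and $G_2$, and is given in the Appendix. The mixture is unique:

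\begin{lemma}
\label{lem:ident}
The law of a random element $T$ of $\CC$ is determined by the operator $\E\,\Phi(T)$.
\end{lemma}

\begin{IEEEproof}
Let $a_s,b_s\in\UU$, $s\le r$, be finite sums of tensors over $\R^M$. For $t\ge1$, let $u_t\in\OO$ send $e_i$ to $e_{(t-1)M+i}$ for $i\le M$. If $a,b$ are among these vectors, then $\ip{u_sa}{Tu_tb}$ takes the same value for all $t\ne s$, because $T$ commutes with permutations of the blocks of basis vectors. The vectors $u_tb$ are orthogonal and have equal norms, so this value is zero by Bessel's inequality.

The products $\prod_sG(u_sa_s)$ and $\prod_sG(u_sb_s)$ have independent factors and so lie in the $r$-th chaos. Their pairing through $\Phi(T)$ is the permanent of the diagonal matrix $(\ip{u_sa_s}{Tu_tb_t})_{s,t}$:
\begin{align}
\Big\langle\prod_sG(u_sa_s),\ \Phi(T)\prod_sG(u_sb_s)\Big\rangle=\prod_s\ip{a_s}{Tb_s}.
\end{align}
Hence $\E\,\Phi(T)$ determines all mixed moments of the matrix entries of $T$, which are bounded.
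\end{IEEEproof}

\begin{lemma}
\label{lem:glue}
Let $\sA_1,\sA_2$ be invariant sub-$\sigma$-algebras of the Gaussian action, and let $V:L^2(\sA_2)\to L^2(\sA_1)$ be induced by an isomorphism of the restricted actions. Then there is a random $T\in\CC$ with
\begin{align}
\E\,\Phi(T)\psi=V\,\E\{\psi\,|\,\sA_2\},\qquad\psi\in L^2(G).\label{eq:glue}
\end{align}
Almost surely, $\Phi(T)=V$ on $L^2(\sA_2)$.
\end{lemma}

\begin{IEEEproof}
Identify the two factors by $V$, and draw $G_1,G_2$ conditionally independently given the common factor. This coupling is invariant and satisfies $\E\,\varphi(G_1)\psi(G_2)=\ip{\varphi}{V\E\{\psi|\sA_2\}}$. Lemma \ref{lem:coupling} gives (\ref{eq:glue}).

For $f\in L^2(\sA_2)$, we have $\|\Phi(T)f\|\le\|f\|=\|Vf\|$. Therefore
\begin{align}
\E\|\Phi(T)f-Vf\|^2\le2\|f\|^2-2\ip{\E\,\Phi(T)f}{Vf}=0.
\end{align}
Applying this to a countable dense set of $f$ proves the last assertion.
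\end{IEEEproof}

\subsection{Existence of the Gauge Pair}
For an invariant sub-$\sigma$-algebra $\sA$, define
\begin{align}
\Sigma(\sA)=\{T\in\CC:\Phi(T)f=f\text{ for all }f\in L^2(\sA)\}.
\end{align}

\begin{proposition}[every ergodic action is a quotient action]
\label{pro:compact}
Every invariant sub-$\sigma$-algebra $\sA$ of the Gaussian action equals $\sA(\KK,\Gamma)$ for a gauge pair. Consequently, every ergodic action of $\OO$ is isomorphic to a quotient action.
\end{proposition}

\begin{IEEEproof}
The set $\Sigma=\Sigma(\sA)$ contains the identity, is weakly compact, and is closed under products. It is also closed under adjoints, since a contraction and its adjoint have the same fixed vectors.

Apply Lemma \ref{lem:glue} with $\sA_1=\sA_2=\sA$ and $V$ the identity. The resulting $T$ lies in $\Sigma$ almost surely, and $\E\,\Phi(T)$ is the conditional expectation given $\sA$. Hence
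\begin{align}
L^2(\sA)=\{f:\Phi(T)f=f\text{ for all }T\in\Sigma\}.\label{eq:fix}
\end{align}

If $P',P''\in\Sigma$ are orthogonal projections, then $(P'P'')^l$ converges strongly to the projection onto the intersection of their ranges. So the orthogonal projections in $\Sigma$ form a downward directed family. Its strong limit $P$ is the least projection in $\Sigma$. Let $\KK$ be the range of $P$, and put $\Gamma=P\Sigma P\subseteq\Sigma$.

For $S\in\Gamma$, the powers $(S^*S)^l$ converge strongly to the projection onto the fixed space of $S^*S$. This projection belongs to $\Sigma$ and is at most $P$, so it equals $P$. Thus $S^*S=P$, and likewise $SS^*=P$. It follows that $\Gamma$ is a group of orthogonal operators on $\KK$. It is weakly compact, and the weak and strong topologies agree on orthogonal operators. So $(\KK,\Gamma)$ is a gauge pair, and $\sA\subseteq\sA(\KK,\Gamma)$.

Conversely, let $f\in L^2(\sA(\KK,\Gamma))$ and $T\in\Sigma$. Since $\Phi(P)f=f$,
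\begin{align}
\ip{\Phi(T)f}{f}=\ip{\Phi(PTP)f}{f}=\|f\|^2.
\end{align}
This forces $\Phi(T)f=f$, and (\ref{eq:fix}) gives $f\in L^2(\sA)$. The second assertion now follows from Proposition \ref{pro:factor}.
\end{IEEEproof}

\subsection{Uniqueness of the Gauge Pair}
\begin{proposition}[every isomorphism is linear]
\label{pro:unique}
The quotient actions of $(\KK_1,\Gamma_1)$ and $(\KK_2,\Gamma_2)$ are isomorphic if and only if there is a surjective linear isometry $T:\KK_2\to\KK_1$ that commutes with $\OO$ and satisfies $T\Gamma_2T^*=\Gamma_1$. Every isomorphism is the restriction of $\Phi(T)$ for such a $T$.
\end{proposition}

\begin{IEEEproof}
Any such $T$ induces an isomorphism. For the converse, write $\sA_i=\sA(\KK_i,\Gamma_i)$, and let $P_i$ be the projection onto $\KK_i$. We first show that
\begin{align}
S\in\Sigma(\sA_i)\quad\Longrightarrow\quad SP_i\in\Gamma_i.\label{eq:galois}
\end{align}
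Let $\gamma$ have the Haar distribution on $\Gamma_i$. The range of $\E\,\Phi(\gamma)$ is $L^2(\sA_i)$, so $\E\,\Phi(S\gamma)=\E\,\Phi(\gamma)$. By Lemma \ref{lem:ident}, $S\gamma$ has the law of $\gamma$. In particular $S\gamma\in\Gamma_i$ for some $\gamma\in\Gamma_i$, and then $SP_i=(S\gamma)\gamma^*\in\Gamma_i$.

Now let $V:L^2(\sA_2)\to L^2(\sA_1)$ be an isomorphism. Lemma \ref{lem:glue} supplies $T\in\CC$ with $\Phi(T)=V$ on $L^2(\sA_2)$, and we may replace $T$ by $P_1TP_2$. For $f\in L^2(\sA_2)$, we have $\ip{\Phi(T^*)Vf}{f}=\|f\|^2$. Hence $\Phi(T^*)=V^{-1}$ on $L^2(\sA_1)$.

By (\ref{eq:galois}), $T^*T\in\Gamma_2$. An orthogonal operator that is positive is the identity, so $T^*T=P_2$. In the same way $TT^*=P_1$. For $\gamma\in\Gamma_2$, the operator $T\gamma T^*$ belongs to $\Sigma(\sA_1)$ and therefore to $\Gamma_1$. The reverse inclusion follows by symmetry.
\end{IEEEproof}

For instance, the action generated by the square $g(x)^2$ of one Gaussian linear form has $\Gamma=\{\pm1\}$. It is therefore not isomorphic to the action generated by $G|_\KK$ for any invariant subspace $\KK$.

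\section{Isotropic Random Fields and Partitions}
\label{sec:fields}
Let $\mathbb S$ be the unit sphere of $H$, and let $E$ be a Polish space. An \emph{isotropic field} on $\mathbb S$ is an $E$-valued process that is continuous in probability and whose law is invariant under $\OO$. It defines an action by $uX(x)=X(ux)$, and we call it ergodic if this action is.

\subsection{Fields on the Sphere}
Let $G_{k,i}(x)$ be $G$ evaluated at $x^{\otimes k}$ in the $(k,i)$-th summand of $\UU$. The $G_{k,i}$ are independent centered Gaussian fields with
\begin{align}
\E\,G_{k,i}(x)G_{k,i}(y)=\ip{x}{y}^k,
\end{align}
i.e., pure $k$-spin fields. Write $\mathbf G(x)=(G_{k,i}(x))_{k,i\ge1}$. For $d=(d_k)$ with $0\le d_k\le\infty$, let $\mathbf G^d(x)$ consist of the entries with $i\le d_k$.

A function $F$ of $\mathbf G^d(e_1)$ is \emph{reduced} if it needs all directions in every degree. Precisely, if $V_k\subseteq\ell^2(d_k)$ are closed subspaces and $F$ is almost surely a function of the variables $\sum_ia_iG_{k,i}(e_1)$ with $a\in V_k$, then $V_k=\ell^2(d_k)$ for every $k$.

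\begin{proposition}[classification of isotropic fields]
\label{pro:fields}
\mbox{}
\begin{enumerate}
\item The ergodic isotropic fields are, in law, exactly the fields $F(\mathbf G^d(x))$ with $F$ measurable and reduced.
\item Two reduced pairs $(d,F)$ and $(d',F')$ give the same law if and only if $d=d'$ and the functions agree almost everywhere after an orthogonal change of variables within each degree.
\item The isotropic fields are, in law, exactly the fields $F(U,\mathbf G(x))$, where $F$ is measurable and $U$ is an independent uniform variable on $[0,1]$.
\end{enumerate}
\end{proposition}

\begin{IEEEproof}
The displayed fields have the stated properties because the Gaussian action is continuous and ergodic. For the converses, let $\mathcal S=\bigoplus_k\ell^2\otimes\mathrm{Sym}^kH\subseteq\UU$, which is the closed span of the vectors $a\otimes x^{\otimes k}$.

We first describe the bounded operators $T$ on $\mathcal S$ that commute with $\OO$. Such an operator preserves the vectors fixed by $\OO_1$, so $T(a\otimes x^{\otimes k})=\sum_lR_{lk}a\otimes x^{\otimes l}$ for all $x\in\mathbb S$. Computing $\ip{T(a\otimes x^{\otimes k})}{b\otimes y^{\otimes l}}$ once with $T$ and once with $T^*$ gives
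\begin{align}
\ip{R_{lk}a}{b}\ip{x}{y}^l=\ip{R_{lk}a}{b}\ip{x}{y}^k.
\end{align}
Hence $R_{lk}=0$ for $l\ne k$, and $T=\bigoplus_kR_{kk}\otimes I$. In particular, the closed invariant subspaces of $\mathcal S$ have the form $\bigoplus_kV_k\otimes\mathrm{Sym}^kH$.

Let $X$ be ergodic. By Proposition \ref{pro:factor}, we may realize it in the Gaussian action. Since $X(e_1)$ is fixed by $\OO_1$, (\ref{eq:fixed}) gives $X(e_1)=F(\mathbf G(e_1))$ for a measurable $F$. Applying $u\in\OO$ gives $X(x)=F(\mathbf G(x))$. The space $\KK$ in the proof of Proposition \ref{pro:compact} is the least invariant subspace such that $X$ is a function of $G|_\KK$. It lies in $\mathcal S$, and choosing orthonormal bases of its components $V_k$ gives a reduced representation. This proves 1).

For a reduced pair, this least subspace is $\bigoplus_k\ell^2(d_k)\otimes\mathrm{Sym}^kH$. Equality in law of two fields defines an isomorphism that sends one field to the other. By Proposition \ref{pro:unique}, it is induced by a surjective isometry, which has the form $\bigoplus_kR_{kk}\otimes I$. This proves 2), whose other direction is immediate.

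For 3), restrict $X$ to the countable dense set $De_1$ and decompose its law into ergodic components under the countable group $D$. We check that almost every component is continuous. Embed $E$ in $[0,1]^{\mathbb N}$, and let $\varphi$ be a coordinate function. A $D$-invariant event $B$ is $\OO$-invariant by continuity, so Schoenberg's theorem \cite{Sch42} gives
\begin{align}
\E\{1_B\,\varphi(X(x))\varphi(X(y))\}=\sum_{k\ge0}a_k(B)\ip{x}{y}^k,\qquad a_k(B)\ge0,\quad\sum_ka_k(B)\le\Pr(B).
\end{align}
By uniqueness of the coefficients, each $a_k$ is additive. It is dominated by $\Pr$, and hence has a density $a_k(\omega)$. For almost every component, the corresponding second moments on $De_1$ are then $\sum_ka_k(\omega)\ip{x}{y}^k$, with $\sum_ka_k(\omega)\le1$.

Almost every component is therefore uniformly continuous in probability and extends to an ergodic isotropic field on $\mathbb S$. The extension has the same one-point law, so it is $E$-valued. The map from $F$ to the law of $F(\mathbf G(\cdot))$ on $De_1$ is continuous for convergence in probability. By 1) and the Jankov--von Neumann selection theorem \cite[Thm.~18.1]{Kec}, a function $F$ can be chosen measurably for almost every component. Encoding the component by $U$ proves 3).
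\end{IEEEproof}

\subsection{Fields on the Whole Space}
The next result extends Schoenberg's Euclidean theorem \cite{Sch38} from covariances to laws.

\begin{corollary}
Let $X$ be an $E$-valued field on $H$ that is continuous in probability. Its law is invariant under all isometries if and only if it is a limit, in finite-dimensional distributions, of fields $F(U,\mathbf G'(x))$, where $\mathbf G'$ is a countable family of independent centered Gaussian fields with covariances of the form $\exp(-c\|x-y\|^2)$, $c>0$.
\end{corollary}

\begin{IEEEproof}
Such limits are invariant. Conversely, for $\epsilon>0$, positive definiteness gives a map $\phi:H\to\mathbb S$ with $\ip{\phi(x)}{\phi(y)}=\exp(-\epsilon\|x-y\|^2)$. Put $r=(2\epsilon)^{-1/2}$. Proposition \ref{pro:fields}, applied to the sphere of radius $r$, represents $X(r\phi(x))$ as $F(U,\mathbf G(\phi(x)))$. The field $G_{k,i}\circ\phi$ has covariance $\exp(-k\epsilon\|x-y\|^2)$.

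As $\epsilon\to0$, we have $\|r\phi(x)-r\phi(y)\|\to\|x-y\|$. The images of finitely many points can thus be moved by isometries so that they converge to the original points. Invariance and continuity complete the proof.
\end{IEEEproof}

\subsection{Collision Probabilities}
Charikar \cite{Cha} gave necessary conditions for a similarity to be the collision probability of a random hash function, and Chierichetti and Kumar \cite{CK} determined the transformations that preserve this property. For continuous angular similarities in all dimensions, we obtain a necessary and sufficient condition.

\begin{corollary}
Let $\kappa:[-1,1]\to[0,1]$ be continuous. The following are equivalent:
\begin{enumerate}
\item for every $n$, there is a random partition of the unit sphere of $\R^n$ in which $x$ and $y$ share a class with probability $\kappa(\ip{x}{y})$;
\item there is a measurable real function $F$ such that $\kappa(t)=\Pr\{F(U,\xi)=F(U,\xi')\}$, where the pairs $(\xi_{k,i},\xi'_{k,i})$ are independent standard Gaussian pairs with correlation $t^k$, independent of $U$.
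\end{enumerate}
\end{corollary}

\begin{IEEEproof}
Given 2), use the level sets of $F(U,\mathbf G(x))$.

Given 1), the law of the partition induced on finitely many points is uniformly continuous in those points, uniformly in $n$, since $\kappa$ is continuous and $\kappa(1)=1$. Average these laws over $O(n)$, take a subsequential limit on $De_1$, and extend by continuity. The result is an invariant random partition of $\mathbb S$ with collision probability $\kappa$. Color its classes by independent uniform variables. This gives an isotropic field in which two given points have the same color exactly when they share a class, almost surely. Now apply Proposition \ref{pro:fields}.
\end{IEEEproof}

\section{Conclusions}
We classified the ergodic measure preserving actions of the infinite orthogonal group. An action is determined by a subrepresentation of a sum of tensor powers together with a compact group of its symmetries. Every such pair occurs, and two pairs give the same action exactly when they are linearly equivalent.

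For random fields on the sphere, the terms of Schoenberg's series thus generate all isotropic laws as well as all isotropic covariances. The number of independent Gaussian fields needed in each degree is an invariant of an ergodic law.

\appendix[A Proof of Lemma \ref{lem:coupling}]
\begin{IEEEproof}
List the restrictions of $G_1$ and $G_2$ to the summands of $\UU$ as a countable family $(g_s)$. Each $g_s$ is isonormal on some $H^{\otimes k}$, $k=k_s$. Define the random tensor
\begin{align}
A_s^n=n^{-k/2}\sum_{\alpha\in\{1,\dots,n\}^k}g_s(e_\alpha)\,e_\alpha.
\end{align}
Fix $M$ and consider tensors $h$ over $\R^M$. Take $W_n$ independent of $(G_1,G_2)$, and let $\Theta_n=[W_n\iota_M]$. By invariance, the family $(g_s(\Theta_n^{\otimes k}h))_{s,h}$ has the same law as $(g_s(h))_{s,h}$.

By linearity, $J(A_s^n,h)=g_s(\zeta_n)$ with $\zeta_n=n^{-k/2}\sum_\alpha J(e_\alpha,h)e_\alpha$. The tensors $\zeta_n$ and $(n^{-1/2}W_n\iota_M)^{\otimes k}h$ agree at every coordinate $\alpha$ with distinct entries. There are $O(n^{k-1})$ other coordinates, each with second moment $O(n^{-k})$. Together with (\ref{eq:poincare}), this gives
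\begin{align}
\E\big|J(A_s^n,h)-g_s(\Theta_n^{\otimes k}h)\big|^2=\E\big\|\zeta_n-\Theta_n^{\otimes k}h\big\|^2\to0.
\end{align}
Hence $(J(A_s^n,h))_{s,h}$ converges in law to $(g_s(h))_{s,h}$.

We now compute the same limit by conditioning on $(G_1,G_2)$. A flattening of $A_s^n$ is a standard Gaussian $p\times q$ matrix divided by $\sqrt{pq}$, with $p,q\ge n$. Its expected operator norm is at most $(\sqrt p+\sqrt q)/\sqrt{pq}$. So $\delta(A_s^n)\to0$ in probability.

By (\ref{eq:cov}), the conditional covariances are determined by the numbers
\begin{align}
c_n(s,t,\sigma)=\ip{A_s^n}{\sigma A_t^n},\qquad k_s=k_t.
\end{align}
Suppose that $g_s$ and $g_t$ come from the same process $G_i$. Then $c_n(s,t,\sigma)$ has variance at most $2n^{-k}$. Its mean is zero for $s\ne t$, and is $n^{z(\sigma)-k}$ for $s=t$, where $z(\sigma)$ is the number of cycles of $\sigma$. It therefore tends in probability to one if $s=t$ and $\sigma$ is the identity, and to zero otherwise.

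In particular $\|A_s^n\|\to1$ in probability, so the whole countable array $c_n$ is tight. Pass to a subsequence, not depending on $M$, along which it converges in law to an array $c$.

Let $L_n$ be a fixed finite linear combination of the variables $J(A_s^n,h)$, and let $v(c_n)$ be its conditional variance. Lemma \ref{lem:clt}, applied along further subsequences, shows that
\begin{align}
\E\{\exp(\mathrm iL_n)\,|\,G_1,G_2\}-\exp(-v(c_n)/2)\to0\quad\text{in probability}.
\end{align}
Taking expectations, we conclude that $(g_s(h))_{s,h}$ is a mixture of centered Gaussian families. Given $c$, the covariance of $g_s(h)$ and $g_t(h')$ is zero for different orders, and is
\begin{align}
\sum_\sigma c(s,t,\sigma)\ip{h}{\sigma h'}\label{eq:limitcov}
\end{align}
for equal orders. Since $M$ is arbitrary, this extends to all $h,h'$ by continuity.

By the limits computed above, both processes are isonormal in almost every component of the mixture. Their cross-covariance is therefore $\ip{a}{Tb}$ for a contraction $T$ that depends measurably on $c$. The expression (\ref{eq:limitcov}) is invariant under $\OO$, so $T\in\CC$. The lemma follows from property 3) of $\Phi$.
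\end{IEEEproof}

\end{document}
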